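\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\Sph}{\mathbb S}
\newcommand{\p}[1]{\bigskip\noindent\textbf{#1.}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\title[Automatic continuity for rotation groups]{Automatic continuity for actions of rotation groups on manifolds}
\author{Claude}
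\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the least dimension in which the abstract group $\SO(n)$ can act discontinuously by homeomorphisms. First, we show that for $n\ge 11$ every action on a compact manifold of dimension less than $2n-4$ is continuous. Second, we show that for $n\ge 9$ every action on $\R^d$ with $d<2n$, or on $\Sph^d$ with $d<2n-1$, is continuous. Actions twisted by field automorphisms of $\C$ show that all three bounds are sharp.
\end{abstract}

\maketitle

\section{Introduction}

Let $\SO(n)$ be the group of rotations of $\R^n$ and let $\Sph^d$ be the $d$-sphere. For a topological manifold $M$, we give its group of homeomorphisms $\Homeo(M)$ the compact-open topology. An \emph{action} of a Lie group $G$ on $M$ means an arbitrary homomorphism $G\to\Homeo(M)$, with no assumption of continuity or measurability.

There are discontinuous actions of $\SO(n)$. Applying a field automorphism of $\C$ to matrix entries gives a homomorphism $\SO(n)\to\SO(n,\C)$. We obtain \emph{twisted actions} on $\C^n=\R^{2n}$, on its sphere of rays $\Sph^{2n-1}$, and on the quadric
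\[
\{[z]\in\C\mathbb P^{n-1} \ | \ z_1^2+\dots+z_n^2=0\},
\]
which is a closed manifold of dimension $2n-4$. In this paper we prove that there are no discontinuous actions in smaller dimensions.

\begin{theorem}
\label{thm:compact}
Let $n\ge 11$ and let $M$ be a compact manifold of dimension $d<2n-4$. Then every homomorphism
\[
\phi:\SO(n)\to\Homeo(M)
\]
is continuous. For each $d\ge 2n-4$ this fails for some closed $d$-manifold.
\end{theorem}

For Euclidean spaces and spheres the range is slightly larger.

\begin{theorem}
\label{thm:sphere}
Let $n\ge 9$. Every homomorphism $\SO(n)\to\Homeo(\R^d)$ is continuous if and only if $d<2n$. Every homomorphism $\SO(n)\to\Homeo(\Sph^d)$ is continuous if and only if $d<2n-1$.
\end{theorem}

The proofs also identify the orbits.

\begin{corollary}
\label{cor:orbits}
In the ranges where Theorems~\ref{thm:compact} and \ref{thm:sphere} give continuity, every orbit is a point, a standard $\Sph^{n-1}$, or a standard $\R\mathbb P^{n-1}$. In particular, for $n\ge 11$, a nontrivial action of $\SO(n)$ on a closed connected manifold of dimension at most $n-1$ is conjugate to the standard action on $\Sph^{n-1}$ or $\R\mathbb P^{n-1}$.
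\end{corollary}

Continuity passes from $\SO(n)$ to any simple Lie group that contains it.

\begin{corollary}
\label{cor:simple}
Let $n\ge 11$ and let $G$ be a connected Lie group with simple Lie algebra that contains $\SO(n)$ as a Lie subgroup. Then every action of $G$ on a compact manifold of dimension less than $2n-4$ is continuous. In particular, every nontrivial action of $\SL(n,\R)$ on $\Sph^{n-1}$ is conjugate to the projective action or its dual.
\end{corollary}

Our proofs repeatedly use the following classical fact.

\begin{theorem}[Cartan, van der Waerden; see \cite{vdW}]
\label{thm:normal}
Let $G$ be $\SU(2)$, or $\SO(k)$ with $k=3$ or $k\ge5$. As an abstract group, $G$ is normally generated by any noncentral element.
\end{theorem}

Thus if one noncentral periodic element acts trivially on a $G$-invariant set, then so does all of $G$. This converts Smith theory for finite subgroups into information about the fixed sets of Lie subgroups. Abelian subgroups alone cannot give continuity, since the circle group has discontinuous automorphisms that fix every element of finite order. We use three kinds of nonabelian finite subgroups. The extension of a finite subgroup of a torus by a Coxeter element produces a point with a large stabilizer. Signed permutation matrices determine the dimensions of the fixed sets through that point. Finally, dihedral groups of order $8$ yield a convexity property of the fixed sets of reflections, and this recovers the usual topology of $\SO(n)$.

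We now describe the earlier work that is closest to ours and record two questions.

\p{Abstract homomorphisms of Lie groups}
The model for our theorems is the following result.

\begin{theorem}[Cartan \cite{Cartan}, van der Waerden \cite{vdW}]
Every homomorphism from a compact connected semisimple Lie group to a compact Lie group is continuous.
\end{theorem}

For noncompact linear targets one must allow for field embeddings, as in the theorem of Borel--Tits on isotropic groups \cite{BT}. Gonen Cohen recently asked how much of the Borel--Tits theorem survives when the target is a group of diffeomorphisms or homeomorphisms. For rational points he showed that continuity fails already in the lowest possible dimension.

\begin{theorem}[Gonen Cohen \cite{GC}]
\label{thm:GC}
For $n\ge2$ there are continuum many pairwise nonconjugate discontinuous homomorphisms $\SL(n,\Q)\to\Homeo(\Sph^{n-1})$.
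\end{theorem}

Corollary~\ref{cor:simple} shows that real points behave differently. For $n\ge 11$, none of the actions in Theorem~\ref{thm:GC} extends to $\SL(n,\R)$, even as an abstract action. It is natural to ask what happens in the first dimension not covered by Theorem~\ref{thm:compact}.

\begin{question}
For large $n$, is every discontinuous action of $\SO(n)$ on a closed connected manifold of dimension $2n-4$ conjugate to a twisted action on the quadric, where we allow any field embedding $\R\to\C$?
\end{question}

\p{Automatic continuity and actions on manifolds}
Mann proved that for a compact manifold $N$, every homomorphism from $\Homeo(N)$ to a separable group is continuous \cite{Mann}, extending results of Rosendal--Solecki and Rosendal in dimensions one and two. Chen--Mann used this to describe actions of $\Homeo_0(N)$ on manifolds of dimension less than $2\dim N$ \cite{CM}. This route is not available for $\SO(n)$. Theorems of Thomas and Kallman show that $\SO(n)$ even embeds in the permutation group of a countable set \cite{Thomas,Kallman}, so any continuity theorem must depend on the target.

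Finite subgroups have mostly been used to show that actions by homeomorphisms are trivial. For example, Bridson--Vogtmann proved that for $n\ge 3$ the group $\SL(n,\Z)$ acts trivially on $\Sph^d$ whenever $d<n-1$ \cite{BV}. Outside the ranges where all actions are trivial, we know of no earlier continuity theorem for actions of $\SO(n)$ by homeomorphisms, even on $\Sph^{n-1}$.

Several of our tools have precedents. Zimmermann bounded the dimension of a homology sphere on which a metacyclic group acts by an eigenvalue argument in the Borel spectral sequence \cite{Zim}. Chen--Lanier adapted his bound to general homeomorphisms and combined it with normal generation by periodic elements \cite{CL}. Lemma~\ref{lem:stabilizer} extends the eigenvalue argument to all closed manifolds and to eigenvalues outside the prime field, using shifted cyclic subgroups in the manner of Carlson \cite{Carlson}. The dimension counts in Lemmas~\ref{lem:local} and \ref{lem:roots} are modeled on Hsiang's geometric weight systems \cite{Hsiang}.

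We do not expect our lower bounds on $n$ to be necessary, but our arguments do not cover small $n$.

\begin{question}
Do Theorems~\ref{thm:compact} and \ref{thm:sphere} hold for all $n\ge 7$?
\end{question}

\subsection*{Outline}
In Section~\ref{sec:sphere} we show that an action is continuous once a large rotation subgroup has a fixed point, and we deduce Theorem~\ref{thm:sphere}. In Section~\ref{sec:compact} we find such a fixed point on any closed manifold of small dimension, and we prove Theorem~\ref{thm:compact} and the corollaries.

\section{Actions on spheres and Euclidean spaces}
\label{sec:sphere}

For a subspace $V\subset\R^n$, let $\Orth(V)$ and $\SO(V)$ be the subgroups of $\Orth(n)$ and $\SO(n)$ that fix $V^\perp$ pointwise. For $v\ne0$, let $r_v$ be the reflection in $v^\perp$. We write $X^H$ for the fixed set of a group $H$ acting on $X$. The goal of this section is the following criterion.

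\begin{proposition}
\label{prop:criterion}
Let $\SO(n)$ act nontrivially on a closed connected manifold $M$ of dimension $d$. Suppose that $\SO(V)$ has a fixed point, where $\dim V=k\ge 9$ and $d<2k$. Then the action is continuous, and every point of $M$ is fixed by a conjugate of $\SO(n-1)$.
\end{proposition}

The proof has three parts. Lemma~\ref{lem:local} shows that the fixed sets through the given point have the same codimensions as in the standard representation. One of these fixed sets carries an action of $\Orth(5)$ by reflections, and Lemma~\ref{lem:reflection} extracts continuity from such an action. Invariance of domain then spreads continuity over all of $M$.

We first list the standard facts that we need about groups.

\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} A compact connected Lie group is divisible, so it acts trivially on any finite set.
\item\label{G2} If $V_1\cap V_2\neq0$, then $\SO(V_1)$ and $\SO(V_2)$ generate $\SO(V_1+V_2)$, because the same holds for their Lie algebras. Applying this to $Q$ and $r_vQ$, we see that if $\dim Q\ge2$ and $v\notin Q^\perp$, then $\Orth(Q)$ and $r_v$ generate $\Orth(Q+\R v)$.
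\item\label{G3} A homomorphism of Polish groups with closed graph is continuous \cite[9.10 and 14.12]{Kechris}. In particular, an action of a compact Lie group on a compact metric space is continuous if $g\mapsto gx$ is continuous for a dense set of points $x$.
\end{enumerate}

Fixed sets of homeomorphisms need not be manifolds, so we work with metrizable cohomology manifolds over $\F_p$, which we call \emph{$\F_p$-manifolds}. They are locally connected, and compact ones have finite \v Cech cohomology groups with $\F_p$ coefficients. We write $\dim_x$ for the dimension of the component containing $x$. The following facts can be found in \cite[Chapters I, V, and XIII]{Borel} and \cite[Sections V.16 and V.20]{Bredon}; see also \cite[Section 4]{BV}.

\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} If a finite $p$-group acts on an $\F_p$-manifold, then each component of its fixed set is an $\F_p$-manifold and is open in the fixed set. The codimension is even if $p$ is odd.
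\item\label{S2} A continuous injection between $\F_p$-manifolds of equal dimension is open. The fixed set of a homeomorphism of order $p$ of a connected $\F_p$-manifold is nowhere dense, and its complement is connected if $p$ is odd.
\item\label{S3} Let $\Sigma$ be a closed subset of an $\F_2$-manifold that is itself an $\F_2$-manifold of codimension one. Then $\Sigma$ separates every sufficiently small connected open neighborhood of any of its points.
\item\label{S4} (Borel's formula.) If an elementary abelian $p$-group $A$ acts on an $\F_p$-manifold $X$ and fixes $x$, then
\[
\dim_xX-\dim_xX^A=\sum_{[A:H]=p}\big(\dim_xX^H-\dim_xX^A\big).
\]
If $X$ is a closed manifold with the mod $p$ homology of a sphere, then all the fixed sets are mod $p$ homology spheres, and the same formula holds for their dimensions. Here the empty set has dimension $-1$.
\end{enumerate}

\begin{lemma}
\label{lem:local}
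Let $\SO(V)$ act nontrivially on a connected $d$-manifold $M$ and fix $x_0$, where $\dim V=k\ge9$ and $d<2k$. Let $W\subset V$ have dimension at least $4$, and let $D_W<\SO(W)$ be the group of diagonal matrices in some orthonormal basis of $W$. Then the component $C_W$ of $x_0$ in $M^{D_W}$ has dimension $d-\dim W$ and is fixed pointwise by $\SO(W)$.
\end{lemma}

In particular $C_W$ is the component of $x_0$ in $M^{\SO(W)}$, and so it does not depend on the basis.

\begin{proof}
Extend the basis to an orthonormal basis $e_1,\dots,e_k$ of $V$, and let $D\cong(\Z/2)^{k-1}$ be the diagonal subgroup of $\SO(V)$. Let $\chi_i$ be the $i$th diagonal entry. The nontrivial characters of $D$ are the products $\chi_I=\prod_{i\in I}\chi_i$ with $1\le|I|\le k/2$, where complementary sets give the same character. Set
\[
\mu(I)=\dim_{x_0}M^{\ker\chi_I}-\dim_{x_0}M^D\ge0.
\]
The signed permutation matrices of determinant one fix $x_0$, so $\mu(I)$ depends only on $|I|$. By \ref{S4}, the sum of $\mu$ over all nontrivial characters is less than $2k$. For each size $|I|\ge2$ there are at least $2k$ characters. Hence $\mu(I)=0$ for $|I|\ge2$, and $\mu(\{i\})\le1$. If $\mu(\{i\})=0$, then $D$ acts trivially by \ref{S4} and \ref{S2}, contrary to Theorem~\ref{thm:normal}. So $\mu(\{i\})=1$. Applying \ref{S4} to the action of $D$ on $M^B$, we find that for every $B<D$,
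\begin{equation}
\label{eq:codim}
d-\dim_{x_0}M^B=\#\{i \ | \ \chi_i\text{ is nontrivial on }B\}.
\end{equation}
This gives the dimension of $C_W$.

Now take distinct basis vectors $e_i,e_j\in W$, let $P$ be their span, and let $B$ be the kernel of $\chi_i\chi_j$ on $D_W$. Since $\dim W\ge4$, the right side of \eqref{eq:codim} is the same for $B$ and $D_W$. By \ref{S2}, $C_W$ is also the component of $x_0$ in $M^B$. The circle $\SO(P)$ commutes with $B$ and fixes $x_0$, so it preserves $C_W$. Some element of $D_W$ conjugates each $t\in\SO(P)$ to $t^{-1}$, so $t^2$ acts trivially on $C_W$. Thus $\SO(P)$ acts trivially on $C_W$. These circles generate $\SO(W)$.
\end{proof}

We turn to reflections, beginning with a standard observation.

\begin{lemma}
\label{lem:sides}
Let $r$ be a nontrivial involution of a connected $\F_2$-manifold $X$. If a closed set $\Sigma\subset\Fix(r)$ separates $X$, then $X\setminus\Sigma$ has exactly two components, and $r$ interchanges them.
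\end{lemma}

\begin{proof}
Let $\Omega$ be a component of $X\setminus\Sigma$. The map that agrees with $r$ on $\Omega\cup r\Omega$ and with the identity elsewhere is a continuous involution. By \ref{S2} it is nontrivial, and so its fixed set is nowhere dense. Hence $\Omega$ and $r\Omega$ are the only components.
\end{proof}

\begin{lemma}
\label{lem:reflection}
Let $\Orth(5)$ act on a compact connected $\F_2$-manifold $X$ and fix $x_0$. For a subspace $Q\subset\R^5$, let $X_Q$ be the component of $x_0$ in $X^{\Orth(Q)}$. Suppose that each $X_Q$ is an $\F_2$-manifold, and that for each nonzero $c\perp Q$ the fixed set of $r_c$ in $X_Q$ has codimension one at $x_0$. Let $\R^5=U\oplus U'$ be an orthogonal splitting with $\dim U=3$. Then
\begin{enumerate}
\item each point of $X_{U'}$ is fixed by $\Orth(Q)$ for some $4$-dimensional $Q\supset U'$, and
\item the action of $\SO(U)$ on $X_{U'}$ is continuous.
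\end{enumerate}
\end{lemma}

\begin{proof}
We will record on which side of each reflection a point lies, and show that these signs are the signs of a linear function.

\step{Step 1: We may assume that each $\Fix(r_v)$ separates $X$.}
Let $\Sigma_v$ be the union of the components of $\Fix(r_v)$ of codimension one. It contains $x_0$. A \emph{sign function for $v$} on an open set is a function $s$ with values in $\{0,\pm1\}$ that vanishes exactly on $\Sigma_v$, is locally constant elsewhere, and satisfies $s\circ r_v=-s$ near each point of $\Sigma_v$. By \ref{S3} and Lemma~\ref{lem:sides}, sign functions exist locally and are locally unique up to sign. Their germs therefore form a double cover of $X$, with a class $w_v\in H^1(X;\F_2)$. We have $g^*w_{gv}=w_v$ for $g\in\Orth(5)$, and $\SO(5)$ acts trivially on $H^1(X;\F_2)$ by \ref{G1}. So $w=w_v$ is independent of $v$ and is $\Orth(5)$-invariant. If $w=0$, there are global sign functions, so each $\Sigma_v$ separates $X$ and equals $\Fix(r_v)$ by Lemma~\ref{lem:sides}.

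Otherwise, let $\tilde X$ be the connected double cover defined by $w$, with deck transformation $\tau$. The action of $\Orth(5)$ lifts uniquely to an action fixing a chosen point $\tilde x_0$ over $x_0$. For each $v$ there is a function $s$ on $\tilde X$ that is locally a sign function for $v$. It is unique up to sign, and $s\circ\tau=-s$ because $w\neq0$. Uniqueness gives $s\circ r_v=\pm s$, and looking near $\tilde x_0$ we see that $s\circ r_v=-s$. A point over $\Sigma_v$ is fixed by one of $r_v$ and $\tau r_v$, and that map must negate $s$ near the point. Hence $\Fix(r_v)=s^{-1}(0)$, which separates $\tilde X$. The set $\tilde X_Q$ is the component of $\tilde x_0$ in the preimage of $X_Q$, and so it covers $X_Q$. Thus $\tilde X$ satisfies the hypotheses, and the conclusions for $\tilde X$ imply those for $X$.

\step{Step 2: Signs.}
By Lemma~\ref{lem:sides}, $\Fix(r_v)$ has two sides, and $r_v$ interchanges them. The stabilizer $\Orth(v^\perp)$ of $v$ preserves each side, because it fixes $X_{v^\perp}$ pointwise and $X_{v^\perp}\not\subset\Fix(r_v)$. We may therefore choose, for all $v\neq0$, sign functions $s_v$ on $X$ such that
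\[
s_{gv}(gx)=s_v(x)\quad\text{and}\quad s_{\lambda v}=s_v\qquad\text{for } g\in\Orth(5),\ \lambda>0.
\]
Taking $g=r_v$ gives $s_{-v}=-s_v$.

\step{Step 3: If $\dim Q\ge2$ and $v$ has projection $c\neq0$ to $Q^\perp$, then $s_v=s_c$ on $X_Q$.}
This is clear if $v\in Q^\perp$. Otherwise, rescale so that $v=\lambda c+\sqrt{1-\lambda^2}\,q$, where $c\in Q^\perp$ and $q\in Q$ are unit vectors and $0<\lambda<1$. The involution $r_c$ acts nontrivially on $X_Q$ and negates $s_c$. By Lemma~\ref{lem:sides}, the two sets $X_Q^\pm=X_Q\cap\{s_c=\pm1\}$ are nonempty and connected. By \ref{G2}, a point of $X_Q$ fixed by $r_v$ is fixed by $r_c$. Hence $s_v$ takes a constant value $\epsilon=\pm1$ on $X_Q^+$. The element $r_cr_q$ negates $v$ and interchanges $X_Q^\pm$, so $s_v=-\epsilon$ on $X_Q^-$. Every other point of $X_Q$ lies in the closures of both sets by \ref{S2}, so $s_v$ vanishes there. Thus $s_v=\epsilon s_c$ on $X_Q$.

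By equivariance, $\epsilon$ depends only on $\lambda$ and $\dim Q$. Restricting the identity to $X_{c^\perp}\subset X_Q$ shows that it depends only on $\lambda$, so we write $\epsilon(\lambda)$. Let $\mu=\sqrt\lambda$ and $\mu'=\sqrt{1-\mu^2}$. Take orthonormal vectors $c,q_1,q_2,q_3$, and set
\[
c'=\mu c+\mu'q_1,\qquad v=\mu c'+\mu'q_2.
\]
On $X_{\langle q_2,q_3\rangle}$ we have $s_v=\epsilon(\mu)s_{c'}$. On its subset $X_{\langle q_1,q_2,q_3\rangle}$ we have $s_{c'}=\epsilon(\mu)s_c$ and $s_v=\epsilon(\lambda)s_c$. Therefore $\epsilon(\lambda)=\epsilon(\mu)^2=1$.

\step{Step 4: If $a$ and $b$ are orthogonal nonzero vectors of equal length, and $s_a(x),s_b(x)\ge0$, then $s_{a+b}(x)\ge0$.}
Applying Lemma~\ref{lem:sides} to the action of $r_b$ on the connected open set $\{s_a=1\}$ shows that $\Omega=\{s_a=s_b=1\}$ is connected. The reflection $r_{a+b}$ sends $a$ to $-b$ and $b$ to $-a$, so it moves $\Omega$ off itself. Hence $s_{a+b}$ is a nonzero constant on $\Omega$. There is a point of $X_{(a+b)^\perp}$ where $s_{a+b}=1$, and this point lies in $\Omega$ by Step 3. So $s_{a+b}=1$ on $\Omega$.

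It remains to see that $x\in\overline\Omega$. By \ref{S2}, $x$ is a limit of points where $s_a$ and $s_b$ are nonzero. Applying those of $r_a$ and $r_b$ that fix $x$, we can move these points into $\Omega$.

\step{Step 5: A map to the $2$-sphere.}
For $x\in X_{U'}$, let
\[
N_x=\{v\in U\setminus\{0\} \ | \ s_v(x)\ge0\}\cup\{0\}.
\]
We claim that the cone $N_x$ is convex. Let $a,b\in N_x$ with $a$, $b$, and $a+b$ nonzero, and let $B$ be the Gram matrix of $a$ and $b$. For large $t$ the matrix $tI-B$ is the Gram matrix of some $a',b'\in U'$. Then $a+a'$ and $b+b'$ are orthogonal and of equal length. Step 3 with $Q=U'$ and Step 4 give $s_{a+b}(x)=s_{a+a'+b+b'}(x)\ge0$, as claimed.

If $N_x=U$, then $s_v(x)=0$ for all nonzero $v\in U$. By Step 3 this holds for all nonzero $v\in\R^5$, so $x$ is fixed by $\Orth(5)$. Let $X'=X_{U'}\setminus X^{\Orth(5)}$. For $x\in X'$, the convex cone $N_x\neq U$ lies in a closed half-space. Since $s_{-v}=-s_v$, there is a unique unit vector $\pi(x)\in U$ such that
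\begin{equation}
\label{eq:sign}
s_v(x)=\operatorname{sign}\langle\pi(x),v\rangle\qquad\text{for all $v\in U$ with }\langle\pi(x),v\rangle\neq0.
\end{equation}
The map $\pi$ from $X'$ to the unit sphere of $U$ is $\Orth(U)$-equivariant. It is also continuous. Indeed, suppose that $x_j\to x$ and $\pi(x_j)\to e\neq\pi(x)$. For $v$ with $\langle\pi(x),v\rangle>0>\langle e,v\rangle$, this contradicts the openness of $\{s_v=1\}$.

\step{Step 6: The map $\pi$ is open, and (1) holds.}
Choose countably many compact sets $K_i\subset X'$ such that every neighborhood of any $x\in X'$ contains a $K_i$ that contains $x$. The boundary of each compact set $\pi(K_i)$ is nowhere dense in the sphere. By the Baire category theorem, some unit vector $e$ lies on none of these boundaries. Then $\pi$ maps each neighborhood of a point of $\pi^{-1}(e)$ onto a neighborhood of $e$. By equivariance the same holds for every unit vector, so $\pi$ is open.

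Let $x\in X'$ and let $v\in U$ be nonzero and orthogonal to $\pi(x)$. If $s_v(x)\neq0$, then by \eqref{eq:sign} a neighborhood of $x$ maps into a closed hemisphere with $\pi(x)$ on its boundary. This is impossible, so $s_v(x)=0$. By Step 3, $r_v$ fixes $x$ for every nonzero $v\in\R^5$ orthogonal to $\pi(x)$. Thus $\Orth(\pi(x)^\perp)$ fixes $x$, which proves (1).

\step{Step 7: Proof of (2).}
By \ref{G3} it suffices to show that if $g_j\to1$ in $\SO(U)$, and the $g_j$ converge uniformly on $X_{U'}$ to a homeomorphism $f$, then $f$ is the identity. Clearly $f$ fixes the points outside $X'$. Let $x\in X'$, and let $t\in\SO(U)$ be a quarter turn about $\pi(x)$. The rotation $g_jt$ fixes a unit vector $e_j\in U$, and we may choose these so that $e_j\to\pi(x)$. Since $\pi$ is open, there are points $x_j\to x$ with $\pi(x_j)=e_j$. By Step 6 we have $g_jtx_j=x_j$ and $tx=x$. Passing to the limit gives $f(x)=x$.
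\end{proof}

We can now prove the criterion.

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
Write $G=\SO(n)$, and let $x_0$ be fixed by $\SO(V)$. By Theorem~\ref{thm:normal}, $\SO(V)$ acts nontrivially, so Lemma~\ref{lem:local} applies. Choose orthogonal subspaces $W_0,U',U\subset V$ of dimensions $4,2,3$, and identify $U\oplus U'$ with $\R^5$. The group $G\cap(\Orth(W_0)\times\Orth(5))$ preserves $X=C_{W_0}$ and acts on it through $\Orth(5)$. For $Q\subset\R^5$, the preimage of $\Orth(Q)$ lies between $D_{W_0\oplus Q}$ and $\SO(W_0\oplus Q)$, so $X_Q=C_{W_0\oplus Q}$. For $c\perp Q$, the component of $x_0$ in the fixed set of $r_c$ on $X_Q$ is $C_{W_0\oplus Q\oplus\R c}$. Thus the hypotheses of Lemma~\ref{lem:reflection} hold.

Set $W=W_0\oplus U'$ and $C=C_W$, so that $\dim W=6$ and $\dim C=d-6$. Lemma~\ref{lem:reflection} and \ref{G2} give the following.
\begin{enumerate}[label=(\alph*)]
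\item Each point of $C$ is fixed by $\SO(W\oplus P)$ for some plane $P\subset U$.
\item The group $\SO(U)$ acts continuously on $C$.
\end{enumerate}
The group $\SO(W^\perp)$ permutes the finitely many components of $M^{D_W}$, so it preserves $C$ by \ref{G1}. Conjugating by it, we see that (a) and (b) hold for every $3$-dimensional $U\subset W^\perp$.

For $x\in C$, by \ref{G2} there is a largest subspace $V_x\supset W$ such that $\SO(V_x)$ fixes $x$. If $V_x^\perp$ contained a plane, then (a) would fail for any $U$ containing that plane. So $V_x$ has codimension at most one. Let $Y=G\cdot C$. Every point of $Y\setminus M^G$ is therefore fixed by $\SO(\ell^\perp)$ for some line $\ell$. This line is unique by \ref{G2}, and we call it the \emph{axis} of the point. Axes of points of $C$ lie in $W^\perp$. It remains to show that $G$ acts continuously on $Y$ and that $Y=M$.

Let $x\in C$ and let $P\subset\R^n$ be any plane. Since $\dim(V_x\cap P^\perp)\ge n-3\ge6$, there is $g\in\SO(V_x)$ with $gW\perp P$. Then $x\in gC$, and $\SO(P)$ acts continuously on $gC$ by (b). As $P$ was arbitrary, it follows that the orbit map $\SO(P)\to M$ of every point of $Y$ is continuous. By \ref{G3}, $\SO(P)$ acts continuously on $\overline Y$. The multiplication map from the product of the $\binom n2$ coordinate circles to $G$ is a local diffeomorphism at the identity. Hence $G$ acts continuously on $\overline Y$. In particular $Y=G\cdot C$ is compact.

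Next we show that $Y\setminus M^G$ is open in $M$. Let $x\in C\setminus M^G$ have axis spanned by the unit vector $e$. Let $C'$ be the open subset of $C$ consisting of the points not fixed by $\SO(W\oplus\R e)$. By \ref{G2}, these are the points of $C\setminus M^G$ whose axis is not orthogonal to $e$, so $x\in C'$. For $w\in W$, let $g_w$ be the rotation from $e$ towards $w$ through the angle $|w|$. Consider the continuous map
\[
\{w\in W \ | \ |w|<1\}\times C'\to M,\qquad (w,y)\mapsto g_wy.
\]
The axis of $g_wy$ projects in $\R e\oplus W$ onto the line through $g_we$, and this line determines $w$. So the map is injective. Its domain is an $\F_2$-manifold of dimension $d$. By \ref{S2}, its image is a neighborhood of $x$ in $M$, and it lies in $Y\setminus M^G$.

Thus $Y\setminus M^G$ is open and closed in $M\setminus M^G$. It is nonempty because $\dim C>\dim C_V$. Applying \ref{S2} to an element of order $3$ shows that $M\setminus M^G$ is connected and dense. Hence $Y=M$.
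\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
An action on $\R^d$ extends to the one-point compactification $\Sph^d$, and an action on $\Sph^d$ extends to the suspension $\Sph^{d+1}$. In both cases the extended action has a global fixed point. Proposition~\ref{prop:criterion} with $V=\R^n$ gives continuity in the stated ranges.

For the converse, choose a transcendental number $\lambda$ with $|\lambda|=1$ and a field automorphism $\sigma$ of $\C$ with $\sigma(\lambda)=2\lambda$. Let $g\in\SO(n)$ have eigenvalues $\lambda,\lambda^{-1},1,\dots,1$. Then $\sigma(g)$ has eigenvalues $2\lambda,(2\lambda)^{-1},1,\dots,1$. So the twisted action on $\R^{2n}$ has an unbounded orbit and is discontinuous. In $\Sph^{2n-1}$, the rays in the eigenline for $2\lambda$ form a $g$-invariant circle that attracts all nearby points. This cannot happen for a continuous action of a compact group, since such an action preserves a metric. Products with $\R$ and suspensions give examples in all higher dimensions.
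\end{proof}

\section{Actions on compact manifolds}
\label{sec:compact}

To apply Proposition~\ref{prop:criterion} to a general closed manifold, we must find a point fixed by a conjugate of $\SO(n-2)$. Lemma~\ref{lem:stabilizer} finds a point whose stabilizer contains a suitably generic $p$-group. Lemma~\ref{lem:roots} then uses normal generation to enlarge that stabilizer.

For both lemmas, let $n\ge11$ and let $\SO(n)$ act on a closed connected manifold $M$ of dimension $d\le 2n-5$. Take an orthogonal decomposition
\[
\R^n=P_1\oplus\dots\oplus P_m\oplus Z,
\]
where the $P_i$ are oriented planes and $\dim Z\in\{1,2\}$. Then $m\ge5$ and $d\le4m-1$, with equality only if $\dim Z=2$. Let $T=\prod\SO(P_i)$, and let $T[j]=(\Z/j)^m$ be its subgroup of elements of order dividing $j$.

Set $h=2m$. By Dirichlet's theorem there is a prime $p\equiv-1 \pmod h$. Let $q=p^2$ and $\K=\F_q$, and let $\zeta\in\K$ be a primitive $h$th root of unity. Note that $\zeta^m=-1$ and $\zeta^p=\zeta^{-1}$. Set
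\[
E=T[p]=\F_p^m,\qquad u=(\zeta,\zeta^2,\dots,\zeta^m)\in E\otimes\K.
\]

\begin{lemma}
\label{lem:stabilizer}
There is a point of $M$ whose stabilizer $A$ in $E$ satisfies $u\in A\otimes\K$.
\end{lemma}

\begin{proof}
Suppose first that $d=4m-1$ and that $M$ has the mod $p$ homology of a sphere. Then $Z$ is a plane. Let $E^+=\F_p^{m+1}$ be the group of elements of order dividing $p$ in $T\times\SO(Z)$. If $E^+$ has no fixed point, then \ref{S4} gives
\[
4m=\sum_{[E^+:H]=p}(\dim M^H+1).
\]
The terms are even and nonnegative, and they are invariant under permutations and even sign changes of the coordinates. As $m\ge5$, any hyperplane $H$ other than a coordinate hyperplane has more than $2m$ images under this group. So only the coordinate hyperplanes contribute, and $2(m+1)$ divides $4m$, which is false. Hence $E^+$ has a fixed point, and we may take $A=E$. We exclude this case from now on.

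Identify each $P_i$ with $\C$. Let $c\in\SO(n)$ act on $\C^m$ by
\[
(z_1,\dots,z_m)\mapsto(z_2,\dots,z_m,\bar z_1)
\]
and on $Z$ by a reflection. Then $c$ has order $h$, it normalizes $T$, and $c\cdot u=\zeta u$. Let $J$ be the augmentation ideal of the group algebra of $T[q^2]$ over $\K$, so that $J/J^2=\K^m$. Since $p\nmid h$, we can lift $u$ to $y\in J$ with $cyc^{-1}=\zeta y$. Let $\Gamma=T[q]$ and $z=y^q$. Since $a^q=a$ for $a\in\K$, the element $z$ is the image of $y$ under the map induced by the $q$th power map $T[q^2]\to\Gamma$. Thus $z$ lies in the augmentation ideal of $\K\Gamma$ and represents $u$ modulo its square, and $czc^{-1}=\zeta z$. Projecting to the first coordinate shows that $y$ and $z$ are nilpotent of orders exactly $q^2$ and $q$. Set
\[
R=\K[z]\ \subset\ R'=\K[y].
\]
Let $C_*(M)$ be the singular chain complex with coefficients in $\K$. We study the hyper-Ext groups $\Ext^i_R(C_*(M),\K)$ in two ways.

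\step{Step 1: These groups are nonzero for arbitrarily large $i$.}
By \ref{G1}, $\SO(n)$ acts trivially on $H_*(M;\K)$. So there is a spectral sequence
\[
E_2^{i,j}=\Ext^i_R(\K,\K)\otimes H^j(M;\K)\ \Longrightarrow\ \Ext_R^{i+j}(C_*(M),\K).
\]
Its differentials $\partial_r$ commute with $c$ and with the action of $\Ext^*_R(\K,\K)$, and $E_2$ is generated under this action by the column $i=0$. There is a similar spectral sequence for $R'$, which maps to this one by restriction.

The ring $\Ext^*_R(\K,\K)$ is the tensor product of an exterior algebra on a class of degree $1$ and a polynomial algebra on a class of degree $2$. The maps in the minimal free resolution of $\K$ alternate between $z$ and $z^{q-1}$. Since $q\equiv1\pmod h$, it follows that $c$ acts on $\Ext^i_R(\K,\K)$ by $\zeta^{-\lceil i/2\rceil}$. The same statements hold for $R'$. This eigenvalue is not $1$ for $1\le i\le 2h-2$, while $c$ acts trivially on the column $i=0$. Hence $\partial_r=0$ for $r\le2h-2$ in both spectral sequences.

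Since $z\in y^2R'$, restriction from $R'$ to $R$ kills $\Ext^1_{R'}(\K,\K)$, and so it kills all classes of odd degree. It is the identity on the column $i=0$. Therefore $\partial_{2h-1}=0$ in the spectral sequence for $R$. As $d\le 2h-1$, the only differential that can be nonzero goes from the row $j=2h-1$ to the row $j=0$. We have excluded the case in which these are exactly the nonzero rows. So some nonzero row survives entirely to $E_\infty$, which completes Step 1.

\step{Step 2: If the lemma fails, then these groups vanish for large $i$.}
Let $x\in M$ have stabilizer $B$ in $\Gamma$. By assumption some linear form on $E$ vanishes on $B\cap E$ but not on $u$. Viewing it as a homomorphism $E/(B\cap E)\to\Z/p\subset\Z/q$, extend it to a homomorphism $\ell:\Gamma/B\to\Z/q$. The reduction of $\ell$ modulo $p$ is the same linear form. So $\ell$ is surjective, and $\Gamma/B\cong\Z/q\times L$ with $L=\ker\ell$. The image of $z$ in $\K[\Z/q]$ lies in the augmentation ideal but not in its square, so $R\to\K[\Z/q]$ is onto. By Nakayama's lemma, $R\otimes\K L\to\K[\Gamma/B]$ is onto. Comparing dimensions, it is an isomorphism. Thus $\K[\Gamma/B]$ is a free $R$-module.

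Choose a $B$-invariant open neighborhood $N$ of $x$ that is disjoint from $\gamma N$ for all $\gamma\in\Gamma\setminus B$. If $O$ is a $\Gamma$-invariant open subset of $\Gamma N$, then
\[
H_j(O;\K)=\K\Gamma\otimes_{\K B}H_j(O\cap N;\K).
\]
As $B$ is a $p$-group, this module has a finite filtration whose quotients are direct sums of copies of $\K[\Gamma/B]$. So it is free over $R$. It vanishes for $j>d$, and hence $\Ext^i_R(C_*(O),\K)=0$ for $i>d$. Finitely many sets $\Gamma N$, say $\nu$ of them, cover $M$. Induction with the Mayer--Vietoris sequence gives $\Ext^i_R(C_*(M),\K)=0$ for $i\ge d+\nu$. This contradicts Step 1.
\end{proof}

Before the second lemma we fix notation for roots. Let $e_1,\dots,e_m$ be the standard basis of $E$ and let $\xi_1,\dots,\xi_m$ be the dual basis. The \emph{long roots} are the forms $\pm\xi_i\pm\xi_j$ with $i\neq j$, and the \emph{short roots} are the forms $\pm\xi_i$. To a long root $\alpha$ we attach the usual root subgroup $G_\alpha\cong\SU(2)$ of $\SO(P_i\oplus P_j)$. To $\alpha=\pm\xi_i$ we attach $G_\alpha=\SO(P_i\oplus Z)$. In each case $E$ normalizes $G_\alpha=G_{-\alpha}$, and the centralizer of $G_\alpha$ in $E$ is $\ker\alpha$.

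\begin{lemma}
\label{lem:roots}
Let $x\in M$ have stabilizer $A$ in $E$, and suppose that $u\in A\otimes\K$. Then $x$ is fixed by a conjugate of $\SO(n-2)$.
\end{lemma}

\begin{proof}
Call two linear forms \emph{parallel} if their restrictions to $A$ are proportional over $\F_p$. For the moment take indices modulo $h$, with $\xi_{i+m}=-\xi_i$, so that $\xi_i(u)=\zeta^i$. For $i\not\equiv j$ we have $(\xi_i-\xi_j)(u)=\zeta^i-\zeta^j\ne0$ and
\[
(\zeta^i-\zeta^j)^{p-1}=\frac{\zeta^{-i}-\zeta^{-j}}{\zeta^i-\zeta^j}=-\zeta^{-i-j}.
\]
Hence no root vanishes on $A$, and parallel forms $\xi_i-\xi_j$ have the same value of $i+j$ modulo $h$. Returning to indices in $\{1,\dots,m\}$, we conclude the following.
\begin{enumerate}[label=(\roman*)]
\item There are $2m$ pairwise nonparallel long roots.
\item For fixed $i$, the roots $\xi_i$ and $\xi_i\pm\xi_j$ with $j\ne i$ are pairwise nonparallel.
\end{enumerate}

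Let $\Psi$ be the set of roots $\alpha$ such that $G_\alpha$ fixes $x$. We claim that
\begin{enumerate}[label=(\roman*),start=3]
\item among any $2m$ pairwise nonparallel roots, one lies in $\Psi$.
\end{enumerate}
Such roots give $2m$ distinct subgroups $A_\alpha=A\cap\ker\alpha$ of index $p$ in $A$. By \ref{S1} and \ref{S4}, the numbers $\dim_xM^{A_\alpha}-\dim_xM^A$ are even and nonnegative, and their sum is at most $d<4m$. So one of them is zero. For that $\alpha$, the component $F$ of $x$ in $M^A$ is also a component of $M^{A_\alpha}$, by \ref{S2}. The group $G_\alpha$ centralizes $A_\alpha$, so it preserves $F$ by \ref{G1}. Take $a\in A\setminus A_\alpha$. The commutators $[a,g]$ with $g\in G_\alpha$ lie in $G_\alpha$ and act trivially on $F$. They form a connected set containing the identity and some other element, so one of them is noncentral. If $\alpha$ is long, Theorem~\ref{thm:normal} shows that $G_\alpha$ acts trivially on $F$. If $\alpha=\pm\xi_i$, the same argument applies to $\SO(P_i\oplus\ell)$ for each line $\ell\subset Z$, and these groups generate $G_\alpha$. This proves (iii).

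From now on we use only (i)--(iii), so we are free to reorder and reorient the planes $P_i$. If $\alpha\in\Psi$, then the Weyl reflection in $\alpha$ is realized by an element of $G_\alpha$, and so it preserves $\Psi$. We therefore get an equivalence relation on $\{1,\dots,m\}$ by setting $i\sim j$ if $i=j$ or one of $\xi_i\pm\xi_j$ lies in $\Psi$. Let $I$ be a largest class and let $l=|I|$. By (i) and (iii), $l\ge2$. We may assume that $I=\{1,\dots,l\}$ and that $\xi_i-\xi_j\in\Psi$ for all distinct $i,j\in I$. Then $\Psi$ is invariant under permutations of $I$. Also $e_i-e_j\in A$ for $i,j\in I$, because this element lies in $G_{\xi_i-\xi_j}$.

Suppose that $l=2$. Since $m\ge5$ and every class has at most two elements, there are distinct $i,j,j'\ge3$ with $i\not\sim j$ and $i\not\sim j'$. Consider the $2m-4$ roots $\xi_1\pm\xi_s$ with $s\ge3$ and the four roots $\xi_i\pm\xi_j$, $\xi_i\pm\xi_{j'}$. None lies in $\Psi$. The roots within each family are pairwise nonparallel by (ii). Those in the second family vanish on $e_1-e_2$, and those in the first do not. This contradicts (iii), so $l\ge3$.

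Now consider the roots
\begin{equation}
\label{eq:roots}
\xi_i\quad\text{and}\quad \xi_i\pm\xi_j,\qquad i\in I,\ j\notin I.
\end{equation}
Two of these with the same $i$ are nonparallel by (ii). Two with first indices $i\ne i'$ are nonparallel as well, since exactly one of them vanishes on $e_i-e_{i''}$, where $i''$ is a third element of $I$. The $2l(m-l)$ long roots in \eqref{eq:roots} lie outside $\Psi$. So $l(m-l)<m$ by (iii), which forces $l\ge m-1$.

If $l=m-1$, then \eqref{eq:roots} has $3(m-1)\ge2m$ members. By (iii), some $\xi_i$ with $i\in I$ lies in $\Psi$, and hence all of them do. By \ref{G2}, the groups $\SO(P_i\oplus Z)$ with $i\in I$ generate $\SO(P_m^\perp)$, which therefore fixes $x$.

If $l=m$, then $A$ contains the kernel of $\xi_1+\dots+\xi_m$. Since $m\ge5$, the roots $\xi_i+\xi_j$ with $i<j$ are pairwise nonproportional on this kernel, and there are $\binom m2\ge2m$ of them. By (iii) one of them lies in $\Psi$, and hence every long root does. The long root subgroups generate $\SO(Z^\perp)$, and $\dim Z^\perp\ge n-2$.
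\end{proof}

We now assemble the proofs of the remaining results.

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
By \ref{G1}, each component of $M$ is invariant. An action on a manifold with boundary extends to the double. So we may assume that $M$ is closed and connected and that the action is nontrivial. By Lemmas~\ref{lem:stabilizer} and \ref{lem:roots}, some $\SO(V)$ with $\dim V=n-2\ge9$ has a fixed point. Since $d<2(n-2)$, Proposition~\ref{prop:criterion} shows that $\phi$ is continuous.

For sharpness, take $\sigma$ and $g$ as in the proof of Theorem~\ref{thm:sphere}. The eigenline of $\sigma(g)$ for $2\lambda$ is isotropic, because $(2\lambda)^2\ne1$. It is therefore an attracting fixed point of $g$ on the quadric. So the twisted action on the quadric preserves no metric and is discontinuous. Products with tori give examples in all dimensions above $2n-4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:orbits}]
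By Proposition~\ref{prop:criterion}, every stabilizer contains a conjugate of $\SO(n-1)$. By \ref{G2}, the only subgroups containing $\SO(n-1)$ are $\SO(n-1)$, its normalizer, and $\SO(n)$. This gives the list of orbits. If $M$ is connected of dimension at most $n-1$, then a nontrivial orbit is compact and, by invariance of domain, open. So it is all of $M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:simple}]
By Theorem~\ref{thm:compact}, the action is continuous on a circle subgroup of $\SO(n)$, and hence on each of its conjugates in $G$. The Lie algebras of these conjugates span a nonzero ideal, so they span the Lie algebra of $G$. Thus the multiplication map from a suitable product of $\dim G$ of these circles to $G$ is a local diffeomorphism at the identity. It follows that the action of $G$ is continuous.

A nontrivial action of $\SL(n,\R)$ has central kernel, so it is nontrivial on $\SO(n)$. On $\Sph^{n-1}$ it is therefore transitive by Corollary~\ref{cor:orbits}, and its stabilizers are closed connected subgroups of codimension $n-1$. It is classical that such a subgroup is the identity component of the stabilizer of a line or of a hyperplane. These two cases give the projective action and its dual.
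\end{proof}

\begin{thebibliography}{99}

\bibitem{Borel}
A.~Borel.
\newblock {\em Seminar on transformation groups}.
\newblock Annals of Mathematics Studies 46. Princeton University Press, 1960.

\bibitem{BT}
A.~Borel and J.~Tits.
\newblock Homomorphismes ``abstraits'' de groupes alg\'ebriques simples.
\newblock {\em Ann. of Math.}, 97:499--571, 1973.

\bibitem{Bredon}
G.~E. Bredon.
\newblock {\em Sheaf theory}, second edition.
\newblock Graduate Texts in Mathematics 170. Springer, 1997.

\bibitem{BV}
M.~R. Bridson and K.~Vogtmann.
\newblock Actions of automorphism groups of free groups on homology spheres and acyclic manifolds.
\newblock {\em Comment. Math. Helv.}, 86:73--90, 2011.

\bibitem{Carlson}
J.~F. Carlson.
\newblock The varieties and the cohomology ring of a module.
\newblock {\em J. Algebra}, 85:104--143, 1983.

\bibitem{Cartan}
\'E.~Cartan.
\newblock Sur les repr\'esentations lin\'eaires des groupes clos.
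\newblock {\em Comment. Math. Helv.}, 2:269--283, 1930.

\bibitem{CL}
L.~Chen and J.~Lanier.
\newblock Constraining mapping class group homomorphisms using finite subgroups.
\newblock arXiv:2112.07843, 2021.

\bibitem{CM}
L.~Chen and K.~Mann.
\newblock Structure theorems for actions of homeomorphism groups.
\newblock arXiv:1902.05117, 2019.

\bibitem{GC}
S.~Gonen Cohen.
\newblock Discontinuous actions of rational special linear groups on manifolds.
\newblock arXiv:2610.15653, 2026.

\bibitem{Hsiang}
W.-Y. Hsiang.
\newblock {\em Cohomology theory of topological transformation groups}.
\newblock Springer, 1975.

\bibitem{Kallman}
R.~R. Kallman.
\newblock Every reasonably sized matrix group is a subgroup of $S_\infty$.
\newblock {\em Fund. Math.}, 164:35--40, 2000.

\bibitem{Kechris}
A.~S. Kechris.
\newblock {\em Classical descriptive set theory}.
\newblock Graduate Texts in Mathematics 156. Springer, 1995.

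\bibitem{Mann}
K.~Mann.
\newblock Automatic continuity for homeomorphism groups and applications.
\newblock {\em Geom. Topol.}, 20:3033--3056, 2016.

\bibitem{Thomas}
S.~Thomas.
\newblock Infinite products of finite simple groups II.
\newblock {\em J. Group Theory}, 2:401--434, 1999.

\bibitem{vdW}
B.~L. van~der Waerden.
\newblock Stetigkeitss\"atze f\"ur halbeinfache Liesche Gruppen.
\newblock {\em Math. Z.}, 36:780--786, 1933.

\bibitem{Zim}
B.~P. Zimmermann.
\newblock On the minimal dimension of a homology sphere on which a finite group acts.
\newblock {\em Math. Proc. Cambridge Philos. Soc.}, 144:397--401, 2008.

\end{thebibliography}

\end{document}
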